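\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\capa}{cap}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{outline}{Outline}

\begin{document}
\title{The lower semicontinuous envelope of the ADM mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ADM mass can drop along a convergent sequence of asymptotically flat $3$-manifolds of nonnegative scalar curvature, and the limit need not be asymptotically flat. We determine which metrics occur as limits with bounded mass, and how small the masses can be. Let $h$ be a complete metric of nonnegative scalar curvature on $\R^3$, without compact minimal surfaces, in which large sets cannot be enclosed by surfaces of bounded area. We prove that the least limiting mass of a sequence converging to $h$ equals the supremum of the Bartnik masses of its compact subsets, and we give a formula for this number in terms of the Green's function. Under a Euclidean-type isoperimetric inequality it is Huisken's isoperimetric mass. The main step is a gluing theorem with no decay hypothesis: every complete metric of nonnegative scalar curvature on $\R^3$ with finite isoperimetric mass can be made exactly Schwarzschild at infinity, keeping any given compact set and adding arbitrarily little mass.
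\end{abstract}

\maketitle

\section{Introduction}
To minimize the total mass by the direct method, or to follow it along a geometric flow, one has to know what becomes of it in a limit. Jauregui \cite{J} proved that if asymptotically flat $3$-manifolds $(M_i,g_i)$ with nonnegative scalar curvature and no compact minimal surfaces converge in the pointed $C^2$ sense to an asymptotically flat $(N,h)$, then
\begin{equation}\label{eqn_lsc}
m_{ADM}(N,h)\le\liminf_{i\to\infty}m_{ADM}(M_i,g_i).
\end{equation}
Jauregui and Lee extended this to $C^0$ convergence, with Huisken's isoperimetric mass on the left \cite{JL}, and to volume-preserving intrinsic flat convergence \cite{JL2}.

These theorems leave two questions open. First, they \emph{assume} that the limit is asymptotically flat in some sense, which does not follow from a bound on the masses. What is the mass of a limit that is not? Second, they give an inequality in one direction only. Which manifolds actually are limits of manifolds of mass at most $m$? Both questions ask for the lower semicontinuous envelope
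\[
\ol m(N,h)=\inf\Big\{\liminf_{i\to\infty}m_{ADM}(M_i,g_i)\;:\;(M_i,g_i)\to(N,h)\Big\}.
\]
Here the convergence is in the pointed $C^0$ Cheeger--Gromov sense, and $\inf\emptyset=+\infty$. As in \cite{HI,JL}, the $M_i$ are \emph{exterior regions}: they are asymptotically flat with nonnegative scalar curvature, their boundaries are minimal or empty, and they contain no other compact minimal surfaces.

Throughout the paper,
\begin{quote}
\emph{$(N,h)$ is a smooth, complete Riemannian manifold of nonnegative scalar curvature, diffeomorphic to $\R^3$.}
\end{quote}
For a compact set $\Omega\subset N$, let $a(\Omega)$ be the infimum of the perimeters of the bounded sets containing $\Omega$. We call $N$ \emph{wide} if $\sup_\Omega a(\Omega)=\infty$. This excludes infinitely deep wells, such as a cylindrical end.

Fix $q\in N$, and let $G$ be the minimal positive solution of $\Delta G=-4\pi\delta_q$. Passing to the metric $(1+tG/2)^4h$ inserts a point mass $t$ at $q$. We measure the mass of the horizon so created, and subtract $t$:
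\begin{equation}\label{eqn_mstar}
\begin{aligned}
A(t)&=\inf_\Sigma\int_\Sigma\Big(1+\frac{tG}2\Big)^4dA,\\
m_*(N,h)&=\liminf_{t\to\infty}\bigg(\sqrt{\frac{A(t)}{16\pi}}-t\bigg).
\end{aligned}
\end{equation}
The infimum is over closed surfaces enclosing $q$. If $G$ does not exist, we put $m_*=+\infty$. We will see that $m_*\ge0$ when $N$ is wide.

Recall also the Bartnik mass \cite{Bartnik}, in the form used by Huisken and Ilmanen \cite{HI}: $m_B(\Omega)$ is the infimum of the ADM masses of the exterior regions that contain an isometric copy of $\Omega$. Our first main result computes the envelope.

\begin{thm}\label{thm_envelope}
Suppose $(N,h)$ is wide.
\begin{enumerate}[(a)]
\item If exterior regions $(M_i,g_i)$ converge to $(N,h)$ in the pointed $C^0$ Cheeger--Gromov sense, then $m_*(N,h)\le\liminf m_{ADM}(M_i,g_i)$.
\item If $N$ contains no compact minimal surfaces and $m_*(N,h)<\infty$, then there are exterior regions $(M_i,g_i)$ with $m_{ADM}(M_i,g_i)\to m_*(N,h)$ such that every compact domain in $N$ embeds isometrically in $M_i$ for large $i$.
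\end{enumerate}
Consequently, if $N$ is wide and contains no compact minimal surfaces, then
\begin{equation}\label{eqn_main}
\ol m(N,h)=\sup_{\Omega\Subset N}m_B(\Omega)=m_*(N,h)\in[0,+\infty].
\end{equation}
\end{thm}

In particular, the envelope is the same for $C^0$ and for $C^\infty$ convergence. Part (b) rests on our second main result.

\begin{thm}\label{thm_gluing}
Suppose $(N,h)$ is wide and $m_*(N,h)<\infty$. Given a compact set $\Omega\subset N$ and $\eps>0$, there is a smooth complete metric of nonnegative scalar curvature on $N$ that equals $h$ on $\Omega$ and, outside a compact set, is isometric to a Schwarzschild end of mass at most $m_*(N,h)+\eps$.
\end{thm}

The third result relates $m_*$ to Huisken's isoperimetric mass \cite{Huisken},
\[
m_{iso}(N,h)=\sup_{\{\Omega_j\}}\limsup_{j\to\infty}\frac2{|\partial\Omega_j|}\bigg(|\Omega_j|-\frac{|\partial\Omega_j|^{3/2}}{6\sqrt\pi}\bigg),
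\]
where the supremum is over exhaustions of $N$ by bounded smooth regions.

\begin{thm}\label{thm_iso}
\begin{enumerate}[(a)]
\item If $m_{iso}(N,h)<\infty$, then $N$ is wide and $m_*(N,h)\le m_{iso}(N,h)$.
\item Suppose $N$ contains no compact minimal surfaces and $|\Omega|\le C|\partial\Omega|^{3/2}$ for all bounded regions $\Omega$. Then the three numbers in \eqref{eqn_main} equal $m_{iso}(N,h)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Every complete metric of nonnegative scalar curvature on $\R^3$ with $m_{iso}<\infty$ can be changed outside any given compact set, keeping the scalar curvature nonnegative, so that it has a Schwarzschild end of mass at most $m_{iso}+\eps$.
\end{cor}

One reason to want these results comes from quasi-local mass. Huisken and Ilmanen proved that the Bartnik masses of an exhaustion of an exterior region converge to its ADM mass \cite[Section 9]{HI}. There the upper bound is free, since the manifold is itself an extension of each of its subsets. Without asymptotic flatness it is not even clear that an extension exists. Theorems \ref{thm_envelope} and \ref{thm_iso} show that Bartnik's mass, defined by extensions, and Huisken's mass, defined by areas and volumes, nevertheless agree at infinity.

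A second reason is the search for the right notion of mass under weak asymptotics. The isoperimetric mass is known to equal the ADM mass when the latter is defined \cite{JL,BFM}. Benatti and Fogagnolo \cite{BF} showed that it equals the harmonic mass of Mazurowski and Yao \cite{MY} for smooth metrics with $|g-\delta|=O(|x|^{-\tau})$, $\tau>\frac12$, nonnegative scalar curvature and no interior compact minimal surfaces. By Theorem \ref{thm_iso} it is also the largest lower semicontinuous extension of the ADM mass, among manifolds as in part (b).

Theorem \ref{thm_gluing} descends from the density and gluing theorems of Schoen and Yau \cite{SY}, Bray \cite{Bray_thesis} and Corvino \cite{Corvino}, which assume asymptotic flatness. The closest result known to us is due to Burkhardt-Guim \cite{BG}. For metrics on $\R^n$ that are uniformly close to $\delta$ and decay in $C^0$ at a rate $\tau>\frac{n-2}2$, she uses Ricci--DeTurck flow to produce asymptotically flat metrics with almost no more mass. Her theorem allows continuous metrics and all dimensions, which ours does not. Ours needs no coordinates at infinity and retains a prescribed compact set.

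We cut $N$ along a sphere that minimizes $\int(G+\alpha)^2(1+G)^2dA$ for a suitable small $\alpha$. The second variation, taken jointly in the surface and in $\alpha$, shows that this sphere is nearly round in an integral sense. This is modeled on Bray's treatment of the isoperimetric profile \cite{Bray_thesis}. For earlier uses of Green's functions and harmonic conformal factors in this subject, see \cite{Bray,MW,AMO,Miao_cap}. We have no pointwise control on the sphere, and its mean curvature may change sign, so the extensions of \cite{ST,MS,CCMM} are not available. Instead we uniformize it, attach the exterior of a Euclidean ball, and solve one linear equation for a conformal factor on both sides at once.

We do not prove a compactness theorem, so the existence of Bartnik minimizers, which was one motivation for \cite{J}, is not settled here.

\begin{outline}
Section \ref{sec_examples} contains examples. Theorem \ref{thm_envelope}(a) is proved in section \ref{sec_lsc}. The nearly round spheres are found in section \ref{sec_spheres}, and are used in section \ref{sec_gluing} to prove Theorems \ref{thm_gluing} and \ref{thm_envelope}(b). Section \ref{sec_iso} gives the proof of Theorem \ref{thm_iso}.
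\end{outline}

\section{Examples}\label{sec_examples}
In examples 1, 2 and 4 the metric is rotationally symmetric about $q$. When $G$ exists, the infimum defining $A(t)$ may then be taken over round spheres, since radial projection onto the smallest of them does not increase area.

\vspace{2mm}
\paragraph{\emph{Example 1 (Schwarzschild end):}}
Suppose $h=u^4\delta$ with $u=1+\frac m{2r}$ outside a compact set. There $G=\frac1{ru}$, so $(1+\frac{tG}2)u=1+\frac{m+t}{2r}$. Thus $A(t)=16\pi(m+t)^2$ for large $t$, and $m_*=m$.

\vspace{2mm}
\paragraph{\emph{Example 2 (Conical end):}}
Suppose $h=dr^2+b^2r^2g_{S^2}$ outside a compact set, with $0<b<1$. There $G=\frac1{b^2r}$, and $A(t)=16\pi t^2/b^2$ for large $t$. Hence $m_*=+\infty$, and $N$ is not a limit of exterior regions of bounded mass.

\vspace{2mm}
\paragraph{\emph{Example 3 (No pointwise decay):}}
Let $v$ be the Newtonian potential of a smooth, compactly supported, nonnegative density that is not identically zero. Put $u(x)=1+\sum_kv(2^k(x-x_k))$, where $|x_k|\to\infty$ rapidly. The partial sums give asymptotically flat metrics of nonnegative scalar curvature and bounded mass that converge to $h=u^4\delta$. But the rescalings of $h$ about $x_k$ converge to a non-flat metric, so $h$ is not even $C^0$ asymptotic to $\delta$ in any chart. The drawstrings of Kazaras and Xu \cite{KX} indicate that such distortions can also be spread along curves, where a large sphere cannot avoid them.

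\vspace{2mm}
\paragraph{\emph{Example 4 (Infinitely deep well):}}
Let $h=ds^2+\tanh^2(s)\,g_{S^2}$. This has positive scalar curvature, no compact minimal surfaces, and no positive Green's function, so $m_*=+\infty$. On the other hand, cutting at large $s$, attaching a Schwarzschild exterior and smoothing shows that $\ol m\le\frac12$; compare \cite[Example 6]{J}. So wideness cannot be dropped from Theorem \ref{thm_envelope}.

\section{Lower semicontinuity without asymptotic flatness of the limit}\label{sec_lsc}
We take the definitions of asymptotic flatness (with one end) and of the ADM mass from \cite{JL}. We write $P(E)$ for the perimeter of a set $E$. A bounded set is \emph{outer-minimizing} if no bounded set containing it has smaller perimeter.

\begin{definition}
Pointed manifolds $(M_i,g_i,p_i)$ converge to $(N,h,q)$ in the \textbf{pointed $C^0$ Cheeger--Gromov sense} if for each $r>0$ some neighborhood of $B_r(q)$ admits, for large $i$, embeddings into $M_i$ whose images contain $B_r(p_i)$ and under which $g_i$ converges uniformly to $h$.
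\end{definition}

We use these embeddings to regard compact subsets of $N$ as subsets of $M_i$. The capacity of a compact set $\Omega$ is $\capa(\Omega)=\frac1{4\pi}\inf\int|\nabla f|^2$, over compactly supported $f$ equal to $1$ on $\Omega$. We rely on the following results.

\begin{thm}[Bray \cite{Bray}]\label{thm_bray}
If $M$ is asymptotically flat with nonnegative scalar curvature, and $\partial M$ is minimal and outer-minimizing, then $|\partial M|\le16\pi m_{ADM}^2$ and $\capa(\partial M)\le m_{ADM}$.
\end{thm}

\begin{thm}[Huisken--Ilmanen \cite{HI}; see also \cite{JL}]\label{thm_HI}
\begin{enumerate}[(i)]
\item An exterior region $M$ is diffeomorphic to $\R^3$ minus finitely many balls. For any asymptotically flat metric of nonnegative scalar curvature on $\R^3$, the part outside the outermost minimal surface is an exterior region, and its boundary is outer-minimizing.
\item Let $\hat M\cong\R^3$ be $M$ with the balls filled in and the metric extended smoothly. If $\Omega$ lies in the interior of $M$, has smooth connected boundary and is outer-minimizing in $\hat M$, then
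\[
m_H(\partial\Omega):=\sqrt{\frac{|\partial\Omega|}{16\pi}}\Big(1-\frac1{16\pi}\int_{\partial\Omega}H^2\Big)\le m_{ADM}(M).
\]
\end{enumerate}
\end{thm}

When $G$ exists, it is the increasing limit of the Dirichlet Green's functions of an exhaustion. It is therefore bounded away from $q$, and by Fatou's lemma
\begin{equation}\label{eqn_energy}
\int_{\{\sigma_1<G<\sigma_2\}}|\nabla G|^2\le4\pi(\sigma_2-\sigma_1),\qquad0\le\sigma_1<\sigma_2.
\end{equation}

\subsection{Minimal surfaces do not escape}
The following lemma takes the place of barriers at infinity. For surfaces that are stable everywhere it goes back to Gromov and Lawson \cite{GL}.

\begin{lemma}\label{lemma_finite}
Let $S$ be a complete, connected, two-sided $C^{1,1}$ surface in an oriented $3$-manifold of nonnegative scalar curvature. Suppose that outside a compact set $S$ is smooth, minimal and stable. If $S$ has finite area, then it is compact.
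\end{lemma}

\begin{proof}
Suppose not. Let $\gamma$ be the induced metric and $K$ its Gauss curvature. We use \cite[Theorem 1]{FC}, whose proof involves only the complement of a compact set. It gives a positive function $e^\psi$ that is a Jacobi field outside a compact set, such that $e^{2\psi}\gamma$ is complete, and it shows that each end of $S$ is conformally a half-cylinder. By the Gauss equation, $\Delta e^\psi\le Ke^\psi$ on the ends.

On one end write $\gamma=e^{2\varphi}(ds^2+d\vartheta^2)$, $s\ge1$. With respect to the flat metric, $\Delta(\varphi+\psi)\le-|\nabla\psi|^2$. Let bars denote averages in $\vartheta$, and let $y=(\bar\varphi+\bar\psi)'$. Then $y'\le-(\bar\psi')^2$. The Cohn-Vossen inequality for the complete, nonnegatively curved metric $e^{2\psi}\gamma$ on $[s,\infty)\times S^1$ gives $y(s)\ge0$. Now
\[
\bar\varphi'=y-\bar\psi'\ge y-s(\bar\psi')^2-\frac1{4s}\ge(sy)'-\frac1{4s}.
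\]
So $\bar\varphi\ge-\frac14\log s-C$, and the end has area at least $2\pi\int_1^\infty e^{2\bar\varphi}ds=\infty$.
\end{proof}

Let $d$ be the distance from $q$. Call $w$ a \emph{weight} if it is smooth and superharmonic on $N\sm\{q\}$ and $w\ge c(1+1/d)$ for some $c>0$. Then $w^4h$ is a complete metric of nonnegative scalar curvature on $N\sm\{q\}$. We will use two elementary observations.
\begin{enumerate}
\item[(O1)] If $E$ contains a neighborhood of $q$ and $\int_{\partial E\cap B_1(q)}d^{-4}\le C$, then $E$ fills at least half of $B_r(q)$ for all $r\le r_0(C)$. Indeed, at a small radius $r$ where it fills exactly half, the relative isoperimetric inequality makes the integral at least $cr^{-2}$.
\item[(O2)] If bounded sets $E_i$ with $P(E_i)\le C$ converge in $L^1_{loc}$ to all of $N$, and $\Omega$ is compact, then along a subsequence $E_i\cup\Omega$ lies in a bounded set of perimeter at most $C+o(1)$. Indeed, by the coarea formula we can take $E_i\cup B_r(q)$ for a suitable large $r$.
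\end{enumerate}

\begin{lemma}\label{lemma_min}
Let $w$ be a weight.
\begin{enumerate}[(i)]
\item Let $E$ be locally perimeter minimizing and of finite perimeter in $(N\sm\{q\},w^4h)$. Unless $E$ or its complement is null, some component of $\partial E$ is a closed surface enclosing $q$.
\item If $N$ is wide, then there is a smooth connected surface of least $w^4h$-area among closed surfaces enclosing $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The boundary of $E$ is nonempty and smooth, and its components are compact by Lemma \ref{lemma_finite}. A component not enclosing $q$ would bound a compact region $D\subset N\sm\{q\}$, and the symmetric difference of $E$ and $D$ would have less perimeter than $E$.

(ii) Minimize the weighted perimeter among sets between $B_{1/i}(q)$ and $B_i(q)$. A subsequence of the minimizers converges to a locally minimizing set $E$, whose weighted perimeter is at most the infimum in question. By (O1), $E$ is not null. By (O2) and wideness, neither is its complement. Now apply (i).
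\end{proof}

\begin{lemma}\label{lemma_hull}
Let exterior regions $M_i$ of bounded mass converge to $N$, and let $\Omega\subset N$ be a compact, connected, smooth domain. Let $F_i\subset\hat M_i$ have least perimeter among bounded sets containing $\Omega$ and $\hat M_i\sm M_i$. Let $F_i^0$ be its component containing $\Omega$. Then, along a subsequence, the $F_i^0$ lie in a fixed compact subset of $N$. In particular, $\liminf P(F_i)\ge a(\Omega)$.
\end{lemma}

\begin{proof}
The surface $\partial F_i$ is $C^{1,1}$, and it is minimal away from $\partial\Omega$ \cite[Theorem 1.3]{HI}. The complement of $F_i^0$ has no bounded component, since filling one in would lower the perimeter. As $\hat M_i\cong\R^3$, it follows that $\partial F_i^0$ is connected. It must touch $\partial\Omega$, for otherwise it would be a compact minimal surface in $M_i$ other than a boundary component.

By Theorem \ref{thm_bray}, $P(F_i)\le|\partial\Omega|_{g_i}+|\partial M_i|$ is bounded. So a subsequence of $F_i$ converges in $L^1_{loc}(N)$ to a set $F$ of finite perimeter that is locally minimizing among sets containing $\Omega$. The density estimates for minimizers are uniform under $C^0$ convergence of the metrics, so $\partial F_i\to\partial F$ locally in the Hausdorff sense.

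Only finitely many components of $\partial F$ meet $\partial\Omega$, and they are compact by Lemma \ref{lemma_finite}. Let $W$ be a bounded neighborhood of their union with $\partial W\cap\partial F=\emptyset$. For large $i$, the connected surface $\partial F_i^0$ meets $W$ but not $\partial W$, so it lies in $W$. The compact region that it bounds in $N$ is also the compact region that it bounds in $\hat M_i$, namely $F_i^0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_envelope}(a)}
We may assume that $m_i=m_{ADM}(M_i,g_i)$ converges to some $m<\infty$. We will show that $G$ exists and that
\begin{equation}\label{eqn_all_t}
A(t)\le16\pi(m+t)^2\qquad\text{for every }t>0.
\end{equation}

Let $G_i$ solve $\Delta G_i=-4\pi\delta_q$ on $M_i$, with Neumann boundary condition and $G_i\to0$ at infinity. Put $w_i=1+tG_i/2$. The metric $w_i^4g_i$ has nonnegative scalar curvature, minimal boundary, and ADM mass $m_i+t$. Small spheres about $q$ and large coordinate spheres are barriers. So there is a bounded set $E_i\subset\hat M_i$ of least weighted perimeter among those containing $\hat M_i\sm M_i$ and a neighborhood of $q$. Its boundary is minimal and outer-minimizing for $w_i^4g_i$, and Theorem \ref{thm_bray} gives
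\begin{equation}\label{eqn_Ei}
P(E_i)\le\int_{\partial E_i}w_i^4\,dA\le16\pi(m_i+t)^2.
\end{equation}

The function $G_i$ dominates the Dirichlet Green's function of $g_i$ on any fixed bounded domain of $N$. Hence $G_i\ge c/d$ near $q$, uniformly in $i$. Pass to a subsequence so that $E_i\to E$ in $L^1_{loc}(N)$. By (O1), $E$ is not null. If $N\sm E$ were null, then (O2), applied in $\hat M_i$, and Lemma \ref{lemma_hull} would give $a(\Omega)\le16\pi(m+t)^2$ for every $\Omega$, contrary to wideness. So $P(E)>0$.

By \eqref{eqn_Ei}, then, $G_i$ cannot tend to infinity locally uniformly. By the Harnack inequality, a subsequence converges locally uniformly on $N\sm\{q\}$ to a harmonic function $G_\infty$. This dominates every Dirichlet Green's function of $h$, so $G$ exists and $G\le G_\infty$. Thus $w=1+tG_\infty/2$ is a weight, and $E$ is locally minimizing for $w^4h$, with perimeter at most $16\pi(m+t)^2$. Lemma \ref{lemma_min}(i) now gives \eqref{eqn_all_t}.\qed

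\section{Nearly round spheres}\label{sec_spheres}
Let $\gamma_0$ be the unit round metric on $S^2$, with area form $dA_0$ and Laplacian $\Delta_0$. A bar now denotes the average with respect to $dA_0$. Norms refer to $\gamma_0$ unless another measure is indicated. We work with sequences, and usually omit the index $j$.

\begin{definition}
Let $0<\eps_j\to0$. For functions $u_j$ on $S^2$, we write $u=O_*(\eps)$ if $\|u_j\|_{W^{1,3/2}}\le C\eps_j$ and $\limsup_j\int e^{p|u_j|}dA_0<\infty$ for every $p$.
\end{definition}

These sequences form a vector space. By the Moser--Trudinger inequality,
\begin{equation}\label{eqn_MT}
\|\nabla u\|_2\le C\eps\quad\Longrightarrow\quad u-\bar u=O_*(\eps),
\end{equation}
and the hypothesis here is conformally invariant. If $u=O_*(\eps)$, then $W^{1,3/2}\subset L^6$ and H\"older's inequality show that $e^u\to1$ in every $L^p$, $p<\infty$, and
\begin{equation}\label{eqn_exp}
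\|e^u-1\|_4+\|\nabla e^u\|_{4/3}\le C\eps,\qquad\ol{e^u}=1+\bar u+O(\eps^2).
\end{equation}

The goal of this section is the following.

\begin{prop}\label{prop_spheres}
Suppose $N$ is wide and $m_*<\infty$. There are compact balls $E_j$ exhausting $N$, numbers $\rho_j\to\infty$ and $\eps_j>0$ with $\rho_j\eps_j^2\to0$, and parametrizations of $\Sigma_j=\partial E_j$ by $S^2$, such that, with respect to $h$:
\begin{enumerate}[(i)]
\item the induced metric is $\rho^2e^{4\theta}\gamma_0$, where $\bar\theta=0$ and $\theta=O_*(\eps)$;
\item the mean curvature is $H=2\rho^{-1}e^{-2\theta}(1+\eta)$, where $\|\eta\|_2\le C\eps$ and $-\rho\bar\eta\to m'$ for some $m'\in[0,m_*]$;
\item $-\partial_\nu G\,dA=\omega\,dA_0$, where $\|\omega\|_{3/2}\le C$.
\end{enumerate}
\end{prop}

The gluing will cost an amount of mass of order $\rho\eps^2$, so it is essential that this tends to zero and is not merely bounded. The proof goes as follows:
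\begin{itemize}
\item Minimize area in a family of conformal metrics $g_\alpha$ that are nearly cylindrical where $G\approx\sqrt\alpha$. Stability writes the excess of the least area over $4\pi$, up to $O(\alpha)$, as a sum of nonnegative terms.
\item Use $m_*<\infty$ to show that the excess has exact order $\sqrt\alpha$ along a sequence.
\item Vary $\alpha$ to show that one term, the first Jacobi eigenvalue, accounts for the whole excess up to $o(\sqrt\alpha)$.
\item Conclude that the other terms are $o(\sqrt\alpha)$, and return to the metric $h$.
\end{itemize}
We need a lemma on uniformization, which is proved at the end of the section.

\begin{lemma}\label{lemma_unif}
Let $\gamma_j$ be smooth metrics on the sphere whose Gauss curvatures have the form $K=1+\Delta_\gamma\psi+f$, where $\|\nabla\psi\|_{L^2(\gamma)}+\|f\|_{L^1(\gamma)}\le C\eps$ and $\eps\to0$. Then in suitable parametrizations $\gamma=e^{2\varphi}\gamma_0$ with $\varphi=O_*(\eps)$.
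\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_spheres}]
\emph{Part 1: the stability identity.}
For $\alpha,\beta>0$ with $\alpha\beta<1$, put
\[
w=\sqrt{(G+\alpha)(1+\beta G)},\qquad\tau=\log\frac{1+\beta G}{G+\alpha},\qquad g=w^4h.
\]
Both factors under the root are harmonic, so $\Delta w=-\frac14w|\nabla\tau|_h^2$. Hence $w$ is a weight, and
\[
R_g=w^{-4}R_h+2|\nabla\tau|_g^2.
\]
Let $\Sigma$ be the minimizer given by Lemma \ref{lemma_min}(ii). Until Part 4, gradients, the outward unit normal $\nu$, and integrals over $\Sigma$ refer to $g$ unless marked otherwise. Since $w^2d\tau=-(1-\alpha\beta)\,dG$,
\begin{equation}\label{eqn_flux}
\partial_\nu\tau\,dA_g=-(1-\alpha\beta)(\partial_\nu G\,dA)_h,\qquad\int_\Sigma\partial_\nu\tau=4\pi(1-\alpha\beta).
\end{equation}
By the Gauss equation, the second variation of area is
\[
J(\zeta)=\int_\Sigma|\nabla^\Sigma\zeta|^2+\big(K-|\nabla\tau|^2-Z\big)\zeta^2,\qquad Z=\tfrac12\big(w^{-4}R_h+|\mathrm{II}|^2\big)\ge0.
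\]
Let $\lambda\ge0$ be the first eigenvalue of $J$, with eigenfunction $e^\psi$. Then
\begin{equation}\label{eqn_K}
K=|\nabla\tau|^2+Z+\lambda+|\nabla^\Sigma\psi|^2+\Delta_\Sigma\psi.
\end{equation}
The integral of the right side is positive by \eqref{eqn_flux}, so $\Sigma$ is a sphere. Integrating \eqref{eqn_K} and using \eqref{eqn_flux}, we get
\begin{equation}\label{eqn_key}
\int_\Sigma\Big(|\nabla\tau-\nu|^2+Z+|\nabla^\Sigma\psi|^2\Big)+\lambda|\Sigma|_g=|\Sigma|_g-4\pi+8\pi\alpha\beta.
\end{equation}
So every surface $S$ enclosing $q$ has $g$-area at least $4\pi-8\pi\alpha\beta$. Letting $\alpha,\beta\to0$ gives
\begin{equation}\label{eqn_G2}
\int_SG^2\,dA_h\ge4\pi.
\end{equation}
Since $(1+tG/2)^4\ge4t^2G^2$, this shows $A(t)\ge16\pi t^2$ and $m_*\ge0$.

\vspace{2mm}
\emph{Part 2: the size of the least area.}
From now on $\beta=1$. Write $g=g_\alpha$, and let $\cA(\alpha)$ be the least area. It is continuous, because $\cA(\alpha)\le\cA(\alpha')\le(\alpha'/\alpha)^2\cA(\alpha)$ for $\alpha\le\alpha'$. Put
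\[
Q(\alpha)=\frac{\cA(\alpha)-4\pi}{\sqrt\alpha},\qquad c=\liminf_{\alpha\to0}Q(\alpha).
\]
From $(G+\alpha)(1+G)\ge(1+\sqrt\alpha)^2G$ and \eqref{eqn_G2}, we have $c\ge16\pi$.

For $\alpha<s<1$ we have $G+s\ge(1-s)(G+\alpha)+(s-\alpha)(1+G)$. The inequality of arithmetic and geometric means gives
\[
\cA(\alpha)\le\frac{s^4A(2/s)}{16(1-s)^2(s-\alpha)^2}.
\]
Along some sequence $s\to0$ we have $A(2/s)=64\pi s^{-2}(1+m_*s+o(s))$. Taking $\alpha=(m_*+2)s^2/2$, we find $\cA(\alpha)\le4\pi\big(1+2(m_*+2)s+o(s)\big)$. So $c\le8\pi\sqrt{2(m_*+2)}$. The two bounds on $c$ say that
\begin{equation}\label{eqn_mprime}
m':=\frac{c^2}{128\pi^2}-2\in[0,m_*].
\end{equation}

Choose $\alpha_j'\to0$ with $Q(\alpha_j')\to c$, and then $\delta_j\to0$ with $\delta_j>Q(\alpha_j')-\inf_{(0,e\alpha_j']}Q$. The function $Q(\alpha)+\delta_j\log^2(\alpha/\alpha_j')$ attains its minimum $c_j$ on $[\alpha_j'/e,e\alpha_j']$ at an interior point $\alpha_j$, and $c_j\to c$. Therefore
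\[
T(\alpha)=4\pi+\sqrt\alpha\,\big(c_j-\delta_j\log^2(\alpha/\alpha_j')\big)
\]
touches $\cA$ from below at $\alpha_j$. At $\alpha=\alpha_j$,
\begin{equation}\label{eqn_T}
\begin{gathered}
\cA=T=4\pi+(c+o(1))\alpha^{1/2},\\
T'=\big(\tfrac c2+o(1)\big)\alpha^{-1/2},\qquad T''=-\big(\tfrac c4+o(1)\big)\alpha^{-3/2}.
\end{gathered}
\end{equation}
Let $\Sigma=\Sigma_j$ be a minimizer for $\alpha=\alpha_j$.

\vspace{2mm}
\emph{Part 3: the eigenvalue takes the whole excess.}
By \eqref{eqn_T}, each term on the left of \eqref{eqn_key} is $O(\sqrt\alpha)$. Equation \eqref{eqn_K} has the form $K=1+\Delta_\Sigma\psi+f$, with
\begin{equation}\label{eqn_f}
\int_\Sigma|f|\le C\Big(\int_\Sigma|\nabla\tau-\nu|^2\Big)^{1/2}+C\sqrt\alpha.
\end{equation}
So Lemma \ref{lemma_unif} applies with $\eps=\alpha^{1/4}$. Note that $|\nabla^\Sigma\tau|\le|\nabla\tau-\nu|$. By \eqref{eqn_MT}, suitable constant multiples of $e^\psi$ and of $e^\tau$ tend to $1$ in every $L^p(\Sigma)$. Normalize $\psi$ so that $e^\psi\to1$.

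Let $k=1/(G+\alpha)$. The area form of $g_{\alpha+\sigma}$ is $(1+\sigma k)^2$ times that of $g_\alpha$. Let $\Sigma_s$ be the normal variation of $\Sigma$ with speed $e^\psi$. The function
\[
\Psi(s,\sigma)=\int_{\Sigma_s}(1+\sigma k)^2-T(\alpha+\sigma)
\]
is nonnegative near $(0,0)$ and vanishes there. The equation $\Psi_\sigma=0$ says that
\[
\int_\Sigma k=\tfrac12T'=(4\pi+o(1))\,r,\qquad\text{where }r:=\frac c{16\pi\sqrt\alpha}.
\]
Since $e^\tau=1+(1-\alpha)k$, this determines the constant multiple above:
\begin{equation}\label{eqn_k}
e^\tau/r\to1\quad\text{and}\quad k/r\to1\qquad\text{in every }L^p(\Sigma).
\end{equation}
Also $\partial_\nu k=e^\tau\partial_\nu\tau/(1-\alpha)$, and $\partial_\nu\tau\to1$ in $L^2(\Sigma)$. As $\Sigma$ is minimal, the second derivatives of $\Psi$ at $(0,0)$ are
\begin{align*}
\Psi_{ss}&=J(e^\psi)=\lambda\int_\Sigma e^{2\psi}=(4\pi+o(1))\lambda,\\
\Psi_{s\sigma}&=2\int_\Sigma e^\psi\partial_\nu k=(8\pi+o(1))r=\big(\tfrac c2+o(1)\big)\alpha^{-1/2},\\
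\Psi_{\sigma\sigma}&=2\int_\Sigma k^2-T''=\big(\tfrac c4+o(1)\big)\alpha^{-3/2}.
\end{align*}
The inequality $\Psi_{ss}\Psi_{\sigma\sigma}\ge\Psi_{s\sigma}^2$ gives $4\pi\lambda\ge(c-o(1))\sqrt\alpha$. But the right side of \eqref{eqn_key} is $(c+o(1))\sqrt\alpha$. Hence we can choose $\eps=\eps_j\ge\sqrt\alpha$ such that
\begin{equation}\label{eqn_improved}
\int_\Sigma|\nabla\tau-\nu|^2+|\nabla^\Sigma\psi|^2\le\eps^2,\qquad\eps^2=o(\sqrt\alpha)=o(1/r).
\end{equation}
By \eqref{eqn_f}, Lemma \ref{lemma_unif} applies again with this smaller $\eps$. So we may write $g_\alpha|_\Sigma=e^{2\varphi}\gamma_0$ with $\varphi=O_*(\eps)$.

\vspace{2mm}
\emph{Part 4: return to $h$.}
On compact subsets of $N\sm\{q\}$, the metrics $g_\alpha$ converge smoothly and $k$ stays bounded. If infinitely many $\Sigma_j$ met such a set, then by the monotonicity formula they would have a definite amount of area in a slightly larger one, contradicting \eqref{eqn_k}. Nor can $\Sigma_j$ lie near $q$, where $k$ is also bounded. Since $\Sigma_j$ is a sphere enclosing $q$, it bounds a ball $E_j$, and these balls exhaust $N$. In particular, $G$ is uniformly bounded on $\Sigma_j$.

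Direct calculation gives
\[
d\log w=-\frac b2\,d\tau,\qquad d\log k=\frac{1+G}{1-\alpha}\,d\tau,\qquad b:=1+\frac{2(G+\alpha)}{1-\alpha}.
\]
The coefficients of $d\tau$ are uniformly bounded on $\Sigma$. By \eqref{eqn_improved} and \eqref{eqn_MT}, each of $\log w$ and $\log k$ is a constant plus $O_*(\eps)$ on $\Sigma$. With \eqref{eqn_k}, this gives $r/k\to1$, and so
\begin{equation}\label{eqn_b}
r(b-1)\to2\qquad\text{in every }L^p.
\end{equation}
The metric induced by $h$ is $w^{-4}e^{2\varphi}\gamma_0$. So (i) holds, with $\rho$ and $\theta$ defined by $\bar\theta=0$ and
\[
\rho e^{2\theta}=w^{-2}e^\varphi=\frac{ke^\varphi}{1+G}.
\]
Divided by $r$, the right side tends to $1$ in measure. Hence $\rho/r\to1$, and $\rho\eps^2\to0$.

Put $X=e^\varphi\partial_\nu\tau$ and $Y=e^\varphi$, where $\nu$ is still the $g_\alpha$-unit normal. By \eqref{eqn_improved} and \eqref{eqn_exp}, $\|X-1\|_2+\|Y-1\|_2\le C\eps$. By \eqref{eqn_flux}, $\omega=XY/(1-\alpha)$, which gives (iii).

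Since $\Sigma$ is minimal for $w^4h$, its mean curvature for $h$ is $H=-4w^2\partial_\nu\log w=2bw^2\partial_\nu\tau$. That is, $1+\eta=bX$. Writing $\eta=b(X-1)+(b-1)$, we see that $\|\eta\|_2\le C\eps$. Finally, \eqref{eqn_flux} and \eqref{eqn_T} give
\[
\ol{XY}=1-\alpha,\qquad\ol{Y^2}=1+\frac{c+o(1)}{4\pi}\sqrt\alpha.
\]
The left sides differ from $\bar X\bar Y$ and $\bar Y^2$ by $O(\eps^2)$. Therefore
\[
\bar X=1-\frac{c+o(1)}{8\pi}\sqrt\alpha=1-\Big(\frac{c^2}{128\pi^2}+o(1)\Big)\frac1r.
\]
By \eqref{eqn_b} and \eqref{eqn_mprime}, $\bar\eta=\bar X-1+(2+o(1))/r=-(m'+o(1))/r$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_unif}]
By Gauss--Bonnet, the area of $\gamma$ tends to $4\pi$. Take any conformal parametrization, $\gamma=e^{2\varphi}\gamma_0$, and normalize $\bar\psi=0$. Let $f_0=e^{2\varphi}f$, so $\|f_0\|_1\le C\eps$. Let $z$ solve $-\Delta_0z=f_0-\bar f_0$ with $\bar z=0$.

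We use the estimate of Brezis and Merle \cite{BM}. Suppose $-\Delta_0u=F-\bar F$ with $\|F\|_1\le C$, and the integral of $|F|$ over some disk is at most $\kappa$. Then $e^{p|u-\bar u|}$ is bounded in $L^1$ on smaller disks, provided $p\kappa<4\pi$. Together with the standard bound $\|z\|_{W^{1,3/2}}\le C\|f_0\|_1$, this gives $z=O_*(\eps)$. Also $\psi=O_*(\eps)$ by \eqref{eqn_MT}. The function $y=\varphi+\psi-z$ satisfies
\begin{equation}\label{eqn_y}
-\Delta_0y=e^{2\varphi}-1+\bar f_0,\qquad e^{2\varphi}=We^{2y},\qquad W=e^{2z-2\psi}.
\end{equation}
Here $W\to1$ in every $L^p$ and $\|W-1\|_2\le C\eps$. By Jensen's inequality, $\bar y=\bar\varphi\le C$. All of this holds for any choice of conformal parametrizations.

We first rule out concentration. Choose the parametrization so that, in a stereographic coordinate, every unit disk has $\gamma$-area at most $\pi$, with equality for the disk centered at $0$. By the Brezis--Merle estimate, $e^{2(y-\bar y)}$ is bounded in $L^{3/2}_{loc}(\R^2)$. So $e^{2\varphi-2\bar y}$ is bounded in $L^{5/4}_{loc}(\R^2)$. Since one disk has area $\pi$, $\bar y$ is bounded below. Thus $y$ is bounded in $W^{2,5/4}_{loc}(\R^2)$, and it subconverges locally uniformly to some $y_\infty$. By \eqref{eqn_y}, $e^{2y_\infty}\gamma_0$ is a conformal metric on $\R^2$ of curvature $1$ and finite area. By Chen and Li \cite{CL}, it is the pullback of $\gamma_0$ by a M\"obius transformation. It has area $4\pi$, so no area is lost at $\infty$.

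After M\"obius transformations, then, $e^{2\varphi}\to1$ in $L^1(S^2)$. By Hersch's balancing argument, further M\"obius transformations, tending to the identity, arrange that $\int x_le^{2\varphi}dA_0=0$ for $l=1,2,3$. Define $z$, $y$ and $W$ anew in this parametrization. Small disks now have uniformly small area, so $e^{2\varphi}$ is bounded in $L^2$. Hence $y$ is bounded in $W^{2,2}$, and $y\to0$ uniformly.

By \eqref{eqn_y} and the balancing, $y$ is orthogonal to $x_1,x_2,x_3$, which span the kernel of $\Delta_0+2$. Moreover,
\[
-(\Delta_0+2)y=(W-1)e^{2y}+(e^{2y}-1-2y)+\bar f_0.
\]
So $\|y\|_{W^{2,2}}\le C\eps+C\|y\|_\infty^2$, and the last term can be absorbed. Hence $\varphi=y+z-\psi=O_*(\eps)$.
\end{proof}

\section{Attaching a Schwarzschild end}\label{sec_gluing}
In this section $N$ is wide and $m_*<\infty$, and we use the notation of Proposition \ref{prop_spheres}. Fix $L$ so large that $\{G\ge L\}$ is a small smooth ball about $q$. By \eqref{eqn_energy}, we can fix a smooth compact ball $\Omega_1$, containing $\{G\ge L\}$ in its interior, such that
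\begin{equation}\label{eqn_Omega1}
\int_{N\sm\Omega_1}|\nabla G|^2\le\frac{4\pi}{m_*+3}.
\end{equation}
We keep track of the capacity of $\Omega_1$, in order to show later that it is not hidden behind a horizon.

\subsection{Conformal gluing}
Attach $\{|x|\ge1\}\subset\R^3$ to $E_j$, using the parametrization of $\Sigma_j$.

\begin{prop}\label{prop_weld}
For large $j$ there are positive harmonic functions $V_j$ on $(E_j,h)$ and $U_j$ on $\{|x|\ge1\}$, smooth up to the boundary, such that $V^4h$ and $\rho^2U^4\delta$ induce the same metric and the same mean curvature on $\Sigma_j$. The resulting Lipschitz metric $\tilde g_j$ is asymptotically flat, and:
\begin{enumerate}[(i)]
\item $m_{ADM}(\tilde g_j)\to m'$;
\item $V_j\to1$ smoothly on compact subsets of $N$;
\item $\liminf\capa(\Omega_1,\tilde g_j)\ge m_*+3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda$ be the Dirichlet-to-Neumann operator of $\{|x|\ge1\}$. It multiplies spherical harmonics of degree $\ell$ by $\ell+1$. We use the norm $\|f\|^2_{H^{1/2}}=\int f\Lambda f\,dA_0$, and the embeddings $W^{1,4/3}\subset H^{1/2}\subset L^4$ and $L^{4/3}\subset H^{-1/2}$. For a function $\zeta$ on $E$, put $\hat\zeta=e^\theta\zeta|_\Sigma$.

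The induced metrics agree if $U=\hat V$ on $S^2$. We take the limit of $U$ at infinity to be
\[
U_\infty=\ol{(1+\eta/2)e^\theta}=1+\tfrac12\bar\eta+O(\eps^2).
\]
Then $\partial_rU=U_\infty-\Lambda\hat V$ on $S^2$, and the mean curvatures agree if
\begin{equation}\label{eqn_match}
\rho e^{3\theta}(HV+4\partial_\nu V)=2U+4\partial_rU.
\end{equation}
Multiply by $\rho\hat\zeta\,dA_0$ and integrate, using $dA=\rho^2e^{4\theta}dA_0$ and the formula for $H$. This shows that the weak form of the problem for $V$ is
\begin{equation}\label{eqn_weak}
B(V,\zeta)=4\rho U_\infty\int_{S^2}\hat\zeta\qquad\text{for all }\zeta\in H^1(E),
\end{equation}
where $B$ is the symmetric form
\[
B(\xi,\zeta)=4\int_E\langle\nabla\xi,\nabla\zeta\rangle+\rho\int_{S^2}\hat\zeta\,(4\Lambda+2\eta)\hat\xi.
\]
Since $\|\eta\|_2\to0$, for large $j$ we have
\begin{equation}\label{eqn_coercive}
B(\zeta,\zeta)\ge4\int_E|\nabla\zeta|^2+\rho\|\hat\zeta\|^2_{H^{1/2}}.
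\end{equation}
Note that this uses nothing about the geometry inside $E$.

So \eqref{eqn_weak} has a unique solution $V$. It is smooth up to $\Sigma$, since \eqref{eqn_match} is an elliptic pseudodifferential equation of order one for $V|_\Sigma$. It minimizes $\frac12B(\zeta,\zeta)-4\rho U_\infty\int\hat\zeta$, and replacing $\zeta$ by $|\zeta|$ does not increase this functional. So $V\ge0$. At a zero of $V$ on $\Sigma$ we would have $\partial_\nu V\le0$, and $\partial_rU>0$ by the Hopf lemma, contradicting \eqref{eqn_match}. Thus $V$ and $U$ are positive.

\vspace{2mm}
\emph{Proof of (i).}
Let $\xi=V-1$ and $F=4U_\infty-(4\Lambda+2\eta)e^\theta$. Then $B(\xi,\zeta)=\rho\int F\hat\zeta$ for all $\zeta$. The choice of $U_\infty$ makes $\bar F=0$, and \eqref{eqn_exp} gives $\|F\|_{H^{-1/2}}\le C\eps$. By \eqref{eqn_coercive},
\begin{equation}\label{eqn_xi}
\|\hat\xi\|_{H^{1/2}}\le C\eps,\qquad\int_E|\nabla V|^2\le C\rho\eps^2\to0.
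\end{equation}
The identity $B(1,\xi)=B(\xi,1)$ reads
\[
\int_{S^2}(4U_\infty-F)\hat\xi=\int_{S^2}Fe^\theta=\int_{S^2}F(e^\theta-1).
\]
Hence the average of $\hat\xi$ is $O(\eps^2)$. On $S^2$ we have $U=e^\theta+\hat\xi$, so $\bar U=1+O(\eps^2)$. At infinity, $U=U_\infty+(\bar U-U_\infty)|x|^{-1}+O(|x|^{-2})$. Therefore
\[
m_{ADM}(\tilde g)=2\rho\,U_\infty(\bar U-U_\infty)=-(1+o(1))\rho\bar\eta+O(\rho\eps^2)\to m'.
\]

\vspace{2mm}
\emph{Proof of (ii).}
If $\zeta\in H^1(E)$ is harmonic in $\Omega_1$, then Green's identity gives
\begin{equation}\label{eqn_green}
4\pi\zeta(q)=\int_{E\cap\{G<L\}}\langle\nabla G,\nabla\zeta\rangle+\int_{S^2}\zeta\omega.
\end{equation}
The last term is bounded by $\|\hat\zeta\|_4\|e^{-\theta}\|_{12}\|\omega\|_{3/2}\le C\|\hat\zeta\|_{H^{1/2}}$. Taking $\zeta=\xi$ and using \eqref{eqn_energy} and \eqref{eqn_xi}, we get $V(q)\to1$. Since $V$ is harmonic and $\nabla V\to0$ in $L^2$, (ii) follows.

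\vspace{2mm}
\emph{Proof of (iii).}
Let $f$ be a compactly supported Lipschitz function on the glued manifold, equal to $1$ on $\Omega_1$. Put $\zeta=Vf$ on $E$. Integrating by parts on both sides of $\Sigma$ and using \eqref{eqn_match}, we find
\begin{align*}
4\int|\nabla f|^2_{\tilde g}\,dV_{\tilde g}&=4\int_EV^2|\nabla f|^2+4\rho\int_{|x|\ge1}U^2|\nabla f|^2\\
&=4\int_E|\nabla\zeta|^2+4\rho\int_{|x|\ge1}|\nabla(Uf)|^2+2\rho\int_{S^2}\eta\hat\zeta^2\;\ge\;B(\zeta,\zeta).
\end{align*}
Suppose that along a subsequence there are such $f$ with energy at most $4\pi C_0$. By \eqref{eqn_coercive}, $\int_E|\nabla\zeta|^2\le4\pi C_0$ and $\|\hat\zeta\|_{H^{1/2}}\to0$. On $\Omega_1$ we have $\zeta=V\to1$ smoothly. So \eqref{eqn_green} and \eqref{eqn_Omega1} give, in the limit,
\[
(4\pi)^2\le\frac{4\pi}{m_*+3}\cdot4\pi C_0.
\]
That is, $C_0\ge m_*+3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_gluing}}
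We show in addition that the new metric can be chosen with
\begin{equation}\label{eqn_cap}
\capa(\Omega_1)\ge m_*+2.
\end{equation}
We may assume that $\Omega$ is a smooth ball containing $\Omega_1$. The glued manifold is diffeomorphic to $N$, by a map that is the identity on $\Omega$. Below, a \emph{regularized minimum} is a smooth concave function of two variables, nondecreasing in each, that equals their minimum unless they are very close. Applied to two harmonic functions, it gives a superharmonic function. We make three modifications of $\tilde g_j$.

\vspace{2mm}
\emph{Smoothing the corner.}
Since the mean curvatures agree, Miao's construction \cite{Miao} applies. One mollifies $\tilde g_j$ in a thin neighborhood of $\Sigma_j$, and then makes a conformal change by a factor that is harmonic outside that neighborhood. The result is a smooth metric $g_j$ of nonnegative scalar curvature, as close to $\tilde g_j$ as we like, both uniformly and in mass. So we may assume that (i)--(iii) hold for $g_j$. On any given compact set $g_j$ is still of the form $V_j^4h$ with $V_j$ harmonic, and near infinity it is still conformally flat with a harmonic factor.

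\vspace{2mm}
\emph{Restoring $h$ on $\Omega$.}
Let $u_j$ be the capacitary potential of $\Omega$ for $g_j$, equal to $1$ on $\Omega$ and tending to $0$ at infinity. The capacities of $\Omega$ are bounded above by (ii) and below by (iii). So a subsequence of $u_j$ converges on $N\sm\Omega$ to a nonconstant harmonic function. Fix a ball $\Omega'$ containing $\Omega$ in its interior. By the strong maximum principle, $u_j\le1-2c_0$ on $\partial\Omega'$ for some $c_0>0$ and all large $j$.

For small $\sigma>0$ put $v_j=1+\sigma(u_j-1+c_0)$. The function $1/V_j$ is $g_j$-harmonic on $\Omega'$. For large $j$ we have $v_j>1/V_j$ near $\Omega$ and $v_j<1/V_j$ near $\partial\Omega'$. Let $v$ be a regularized minimum of $v_j$ and $1/V_j$ on $\Omega'$, and let $v=v_j$ elsewhere. Then $v$ is smooth and superharmonic, and $v=1+O(\sigma)$. The metric $v^4g_j$ has nonnegative scalar curvature and equals $h$ on $\Omega$. Its mass is $m_{ADM}(g_j)+O(\sigma)$, uniformly in $j$.

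\vspace{2mm}
\emph{Making the end Schwarzschild.}
This step is due to Bray \cite{Bray_thesis}. Near infinity the metric is $U^4\delta$, with $U=b_0+b_1|x|^{-1}+O(|x|^{-2})$ harmonic. For large $r$, the harmonic function
\[
U'=b_0-\frac\sigma{2r}+\frac{b_1+\sigma}{|x|}
\]
is greater than $U$ on $|x|=r$ and less than $U$ on $|x|=4r$. Replace $U$ by a regularized minimum of $U$ and $U'$ between these spheres, and by $U'$ outside. This changes the metric by a factor $1+O(\sigma)$ and the mass by $O(\sigma)$, where $\sigma$ may now be chosen anew, as small as we like.

The final mass is arbitrarily close to $m'\le m_*$. All three changes are bi-Lipschitz with constant close to $1$, so \eqref{eqn_cap} holds.\qed

\subsection{Proof of Theorem \ref{thm_envelope}(b) and of \eqref{eqn_main}}
Apply Theorem \ref{thm_gluing} along an exhaustion of $N$, with $\eps=1/i$. This gives metrics $g_i$ satisfying \eqref{eqn_cap}. Let $M_i$ be the exterior region of $g_i$. Its boundary is a stable minimal surface, of area at most $16\pi(m_*+1)^2$ by Theorem \ref{thm_bray}.

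Suppose infinitely many $\partial M_i$ meet a fixed compact set. By the curvature estimate for stable minimal surfaces, a subsequence converges to a nonempty, properly embedded, stable minimal surface of finite area in $(N,h)$. Its components are compact by Lemma \ref{lemma_finite}, contrary to hypothesis.

So a compact connected set $\Omega\supset\Omega_1$ is disjoint from $\partial M_i$ for large $i$. If $\Omega$ were not contained in $M_i$, then $\partial M_i$ would enclose it, and Theorem \ref{thm_bray} would give
\[
m_*+2\le\capa(\Omega_1)\le\capa(\partial M_i)\le m_{ADM}(g_i)\le m_*+1.
\]
Hence $\Omega\subset M_i$ for large $i$. Thus $M_i\to N$, and $\limsup m_{ADM}(g_i)\le m_*$. By part (a), the masses converge to $m_*$.

Parts (a) and (b) give $\ol m=m_*$, and part (b) gives $m_B(\Omega)\le m_*$ for every $\Omega$. Conversely, nearly optimal extensions of the members of an exhaustion converge to $N$, so $\ol m\le\sup m_B(\Omega)$. This proves \eqref{eqn_main}.\qed

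\vspace{2mm}
Under the hypotheses of \eqref{eqn_main}, it follows that $m_*$ does not depend on $q$. By \eqref{eqn_all_t}, the $\liminf$ in \eqref{eqn_mstar} is then a limit, and it is also the supremum over $t>0$.

\section{The envelope and the isoperimetric mass}\label{sec_iso}
It remains to prove Theorem \ref{thm_iso}. Corollary \ref{cor} follows from its part (a) and Theorem \ref{thm_gluing}.

\begin{proof}[Proof of Theorem \ref{thm_iso}(a)]
Fix a real number $m>m_{iso}$. There is a compact set $\Omega_0$ such that every bounded smooth region $\Omega\supset\Omega_0$ satisfies
\begin{equation}\label{eqn_iso}
|\Omega|\le\Phi(s):=\tfrac{4\pi}3s^3+2\pi ms^2,\qquad\text{where }|\partial\Omega|=4\pi s^2.
\end{equation}
If $N$ had finite volume, the coarea formula would give an exhaustion with $s\to0$, contradicting \eqref{eqn_iso}. So $N$ has infinite volume, and then \eqref{eqn_iso} shows that $N$ is wide.

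We now use the classical symmetrization estimate for Green's functions. Let $G_D$ be the Dirichlet Green's function of a large domain $D$, and let $v_D(\sigma)=|\{G_D>\sigma\}|$. For $\sigma$ below a threshold independent of $D$, the set $\{G_D>\sigma\}$ contains $\Omega_0$ and has large volume. So we can write $v_D(\sigma)=\Phi(s(\sigma))$, with $s(\sigma)$ in the range where $\Phi$ is increasing. By \eqref{eqn_iso}, the coarea formula and the Cauchy--Schwarz inequality,
\[
-v_D'(\sigma)\ge\frac{|\{G_D=\sigma\}|^2}{4\pi}\ge4\pi s(\sigma)^4
\]
for almost every such $\sigma$. Integrating, we get
\[
\sigma\le\int_{s(\sigma)}^\infty\frac{\Phi'(s)}{4\pi s^4}\,ds=\frac1{s(\sigma)}+\frac m{2s(\sigma)^2}.
\]
Hence $s(\sigma)\le\sigma^{-1}+\frac m2+O(\sigma)$, and
\begin{equation}\label{eqn_vol}
v_D(\sigma)\le\tfrac{4\pi}3\sigma^{-3}+4\pi m\sigma^{-2}+O(\sigma^{-1}),
\end{equation}
uniformly in $D$. As $N$ has infinite volume, $G_D$ cannot diverge as $D$ exhausts $N$. So $G$ exists, and $v(\sigma)=|\{G>\sigma\}|$ also satisfies \eqref{eqn_vol}.

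Suppose $m<m''<m_*$, and let $\sigma$ be a small regular value of $G$. The set $\{G>\sigma\}$ has finite volume, so it can be truncated far from $q$ while adding arbitrarily little area. Since $G$ is bounded there, we can test the definition of $A(2/\sigma)$ with the truncated sets. This gives
\[
16\,|\{G=\sigma\}|\ge A(2/\sigma)\ge16\pi\,(2/\sigma+m'')^2.
\]
By \eqref{eqn_energy}, $\int_{\{G=\sigma\}}|\nabla G|\le4\pi$ for almost every $\sigma$. So $-v'(\sigma)\ge4\pi\sigma^{-4}(1+m''\sigma/2)^4$, and
\[
v(\sigma)\ge\tfrac{4\pi}3\sigma^{-3}+4\pi m''\sigma^{-2}-O(\sigma^{-1}).
\]
This contradicts \eqref{eqn_vol}. Hence $m_*\le m$.
\end{proof}

For part (b) we use the principle, due to Huisken and to Jauregui and Lee \cite{JL}, that a bound on Hawking masses bounds the isoperimetric mass. We give a variational argument in place of their mean curvature flow.

\begin{proof}[Proof of Theorem \ref{thm_iso}(b)]
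The isoperimetric inequality implies that $N$ has infinite volume and is wide. So \eqref{eqn_main} holds. By part (a), it is enough to show $m_{iso}\le m_*$ when $m_*<\infty$.

First we claim that every compact, connected, smooth, outer-minimizing $\Omega\subset N$ satisfies
\begin{equation}\label{eqn_hawking}
m_H(\partial\Omega)\le m_*.
\end{equation}
Such a set has connected complement, hence connected boundary. Apply Lemma \ref{lemma_hull} to the sequence of Theorem \ref{thm_envelope}(b). Along a subsequence, $F_i^0$ lies in the region where $g_i=h$, so $P(F_i^0)\ge P(\Omega)$. We may therefore replace $F_i^0$ by $\Omega$. Then $\Omega$ is a component of an outer-minimizing set in $\hat M_i$, and so is itself outer-minimizing there. Theorem \ref{thm_HI}(ii) gives \eqref{eqn_hawking}.

Fix $m>m_*$ and $\sigma>0$, and let $0<f\le1$ be a smooth function tending to $0$ at infinity. Among sets of finite volume and perimeter, maximize
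\[
\mathcal I(E)=\int_Ef-\chi(P(E)),\qquad\chi(P)=\frac{P^{3/2}}{6\sqrt\pi}+\frac m2P+\sigma P^2.
\]
By the isoperimetric inequality, a maximizing sequence has bounded perimeter and volume. Since $f\to0$ at infinity, a maximizer $E$ exists. We claim that $\mathcal I(E)\le C_1$, with $C_1$ independent of $f$ and $\sigma$. We may assume $E$ is nonempty.

Comparing $E$ with $E\cap B_r(q)$ shows that $y(r)=|E\sm B_r(q)|$ satisfies $y^{2/3}\le C(y-y')$. So $y$ vanishes for large $r$, and $E$ is bounded. Its boundary is smooth, with $H=f/\chi'(P(E))$. Writing $P(E)=4\pi s^2$, we get
\[
0<H\le\frac2{s+m}.
\]
Since $f>0$ and $\chi$ is increasing, $E$ is outer-minimizing, and so is each of its components. Let $4\pi s_1^2$ be the largest perimeter of a component.

\vspace{2mm}
\emph{Case 1: $s_1\le3m_*$.} Applying the isoperimetric inequality to each component gives $|E|\le CP(E)$. So $\mathcal I(E)\le\sup_P\big(CP-P^{3/2}/(6\sqrt\pi)\big)$.

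\vspace{2mm}
\emph{Case 2: $s_1>3m_*$.} The function $s^{-2}(1-2m_*/s)$ is decreasing for $s>3m_*$. So \eqref{eqn_hawking} gives
\[
\frac4{(s+m)^2}\ge\max H^2\ge\frac4{s_1^2}\Big(1-\frac{2m_*}{s_1}\Big)\ge\frac4{s^2}\Big(1-\frac{2m_*}s\Big).
\]
Since $m>m_*$, this bounds $s$ in terms of $m$ and $m_*$. The isoperimetric inequality then bounds $|E|$, and hence $\mathcal I(E)$.

\vspace{2mm}
This proves the claim. Letting $f\to1$ and $\sigma\to0$, we find that every bounded region satisfies
\[
|\Omega|\le\frac{|\partial\Omega|^{3/2}}{6\sqrt\pi}+\frac m2|\partial\Omega|+C_1.
\]
Along any exhaustion $|\partial\Omega|\to\infty$, so $m_{iso}\le m$.
\end{proof}

Our results do not cover manifolds that are not wide. Example 4 suggests the conjecture that if such an $N$ contains no compact minimal surfaces, then $16\pi\,\ol m(N,h)^2=\sup_\Omega a(\Omega)$.

\end{document}
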